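# Canonical Commutation Relations and the Absence of Asymptotic Freedom for Scalar Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an asymptotically free Wightman theory of finitely many scalar fields in four spacetime dimensions is free. Asymptotic freedom means here that the rescaled fields obey a uniform energy bound, that they converge to free massless fields, and that the normalized source $\Box\phi$ creates in this limit only states of those free fields. No Lagrangian, perturbation series or lattice approximation is assumed. We show that the source comes asymptotically from a quartic potential, derive the one-loop flow of this potential from the axioms, and exclude the unstable couplings by positivity of the energy. For fields satisfying the canonical commutation relations, the first two conditions are automatic. Such fields can therefore interact only if further degrees of freedom appear at short distances.

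## I. Introduction

The canonical commutation relations (CCR) have been the starting point for the quantization of Bose fields since Dirac's work on radiation [10]. For real scalar fields $\phi=(\phi_1,\dots,\phi_r)$ with momenta $\pi=\partial_t\phi$, they are the equal-time relations
$$[\phi_a(\mathbf x),\pi_b(\mathbf y)]=i\delta_{ab}\,\delta(\mathbf x-\mathbf y),\qquad [\phi_a(\mathbf x),\phi_b(\mathbf y)]=[\pi_a(\mathbf x),\pi_b(\mathbf y)]=0 .$$
They admit uncountably many inequivalent irreducible representations [15]. An interacting relativistic field cannot live in a Fock representation [16], and under a cyclicity assumption the representation and its vacuum determine the Hamiltonian [3]. To look for interactions is therefore to look for representations. With this motive, Florig and Summers [12] constructed a large class of representations from nonlinear transformations $p_k\mapsto p_k+\Lambda_k(q)$, and left open which new dynamics they can carry. We take up the dynamical question for relativistic fields in four spacetime dimensions, without restricting the representation to any particular class.

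The CCR force the leading short-distance singularity of a field to be that of a free field. The question thus belongs to a wider one: can a theory containing only scalar fields be asymptotically free and yet interact? In perturbation theory the answer is no [29][9], apart from Symanzik's negative quartic coupling [28], whose energy is expected to be unbounded below.

Rigorous results have required further structure. Following Powers' theorem on Fermi fields [22], Baumann [4] proved that an irreducible canonical field is free in more than three space dimensions, assuming among other things that $\partial_t^2\phi$ exists at sharp times. In three space dimensions he obtained restrictions on the interaction. The triviality theorems [1][14][2] concern limits of ferromagnetic lattice models. Outside these classes, asymptotically free scalar interactions continue to be proposed. Negative couplings are studied in [25]. Nonpolynomial potentials were suggested in [17] and criticized in [7]. Recently Kopper [19] constructed asymptotically free solutions of the full flow equations with nonpolynomial boundary conditions, leaving reflection positivity open. See [23] for a discussion of what the triviality theorems do not decide.

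We shall prove the negative answer within the Wightman axioms, for any finite number of scalar fields. Consider the rescaled fields $\phi_\delta(x)=\delta Z(\delta)\phi(\delta x)$. We assume that they satisfy an energy bound uniformly in $\delta$ and converge to free massless fields as $\delta\to0$. The vectors $\Box\phi_\delta\,\Omega$ then tend to zero. Our third assumption, which expresses that nothing but these scalars is present, is that after normalization the vectors lie asymptotically in the Fock space of the limit fields. The conclusion is that $\phi$ is free.

The expected mechanism is easily described for one field. If $\Box\phi_\delta\approx-v_1\phi_\delta-\frac12v_2\phi_\delta^2-\frac16v_3\phi_\delta^3$, then to leading order in $\tau=\log(1/\delta)$ one should have
$$\begin{aligned}
&\text{(mass)} & dv_1/d\tau&=-2v_1,\\
&\text{(cubic)} & dv_2/d\tau&=-v_2,\\
&\text{(quartic)} & dv_3/d\tau&=\tfrac{3}{16\pi^2}\,v_3^2 .
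\end{aligned}$$
A solution tending to zero is a pure mass term, or has $v_3<0$, or has $v_3=0\neq v_2$. The last two potentials are unbounded below. This is essentially the argument of Coleman and Gross [9], together with that of Baym [5]. The task is to carry it out when no potential, no field equation and no expansion in a coupling is given.

Chapter II fixes the setting and states the hypotheses (Definition 2.1). In Section 3.1 we introduce a quantity measuring the size of the source at each scale. In Section 3.2 we show that the source, divided by this quantity, comes in the limit from a potential of degree at most four (Theorem 3.2.3). This step adapts the partitions of unity of [22][4] and is related to Epstein's description of the Borchers class of a free field [11].

In Chapter IV we define running couplings by multiple commutators, derive their flow (Proposition 4.2), and turn positivity of the energy into an inequality among them (Proposition 4.4). Chapter V contains the main result, Theorem 5.1. In Chapter VI we show that the CCR imply the first two hypotheses, even when $\pi$ is only a quadratic form. This yields Theorem 6.4 on canonical fields. The third hypothesis cannot be omitted, and we do not derive it from irreducibility at a fixed scale. Its status is discussed at the end of Chapter VI.

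## II. Notation and General Setting

We write $x=(t,\mathbf x)$ for points of Minkowski space $\mathbb R^4$, $|x|$ for the Euclidean norm, and $\Box=\partial_t^2-\Delta$. A dot denotes a time derivative. Throughout, $\phi=(\phi_1,\dots,\phi_r)$ is a family of Hermitian scalar fields satisfying the Wightman axioms [26] on a Hilbert space $\mathcal K$, with vacuum $\Omega$, Hamiltonian $H\ge0$ and vacuum expectation $\langle\cdot\rangle$. After subtracting constants, $\langle\phi\rangle=0$.

Test functions take values in $\mathbb C^r$, whose standard basis is $e_1,\dots,e_r$, and $f_y$ is the translate of $f$ by $y$. A *polynomial* $Q$ is an element of the tensor algebra over the test functions, and $Q(\phi)$ is the corresponding operator. It is *local* if its test functions have compact support. Constants $C,c>0$ do not depend on the scale $\delta$ and may change from line to line.

We use the Reeh–Schlieder argument [26] in the following form. A continuous, polynomially bounded, vector-valued function on $\mathbb R^4$, whose Fourier transform is supported in the closed forward cone, vanishes identically if it vanishes on an open set. In particular, a local polynomial in the fields which annihilates $\Omega$ is zero.

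Let $\varphi$ denote $r$ independent free massless fields on the Fock space $\mathcal F$, whose vacuum is also written $\Omega$. With $G=G_{\rm ret}-G_{\rm adv}$ the difference of the Green functions of $\Box$, one has $-i[\varphi(f),\varphi(x)]=(Gf)(x)$. If $\Theta(t)$ is a smooth step from $0$ to $1$ and $f$ has compact support, then
$$f=\Box h+[\Box,\Theta]Gf,\qquad h=\Theta G_{\rm adv}f+(1-\Theta)G_{\rm ret}f, \tag{2.1}$$
and both terms have compact support. Conversely, $G[\Box,\Theta]b=b$ for every smooth solution of $\Box b=0$.

Given invertible real matrices $Z(\delta)$, $0<\delta\le1$, put
$$\phi_\delta(x)=\delta Z(\delta)\phi(\delta x),\qquad j_\delta=\Box\phi_\delta .$$
Then $\phi_\delta$ is a Wightman field with Hamiltonian $\delta H$, and we call $j_\delta$ its *source*. Let $g_0(x)=e^{-|x|^2}$ and $\sigma(\delta)=\max_a\|j_\delta(g_0e_a)\Omega\|$.

**Definition 2.1.** *The fields $\phi$ form an* asymptotically free scalar theory *if, for some choice of $Z(\delta)$, the following hold.*

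*(A1) There is a Schwartz seminorm $|\cdot|$ such that $\pm\phi_\delta(f)\le|f|\,(1+\delta H)$ as forms, for all real $f$ and all $\delta$.*

*(A2) The Wightman functions of $\phi_\delta$ converge to those of $\varphi$ as $\delta\to0$.*

*(A3) For every $\epsilon>0$ there is a finite set $\mathcal P$ of polynomials such that, for all small $\delta$ and each $a$, some $Q\in\mathcal P$ satisfies*
$$\|j_\delta(g_0e_a)\Omega-\sigma(\delta)\,Q(\phi_\delta)\Omega\|\le\epsilon\,\sigma(\delta).$$

Condition (A3) says that at short distances the source is some function of the fields themselves. It prescribes neither the form of this function nor the rate at which $\sigma(\delta)$ decreases. Free fields of any masses satisfy all three conditions. We assume (A1)–(A3) until the end of Chapter V.

The commutator of $\phi_\delta(f)$ with $\delta H$ is a multiple of $\phi_\delta(\dot f)$. By (A1), all iterated commutators are therefore form bounded by $1+\delta H$. The standard commutator theorems ([24], Section X.5, and [13]) give the following.

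**Lemma 2.2.** *For real $f$, the operator $\phi_\delta(f)$ is essentially self-adjoint on $\mathcal D=\bigcap_lD(H^l)$, and for $l\ge0$*
$$\|(1+\delta H)^l\phi_\delta(f)(1+\delta H)^{-l-1}\|\le|f|_l,\qquad \|(1+\delta H)^le^{i\phi_\delta(f)}(1+\delta H)^{-l}\|\le e^{|f|_l},$$
*with Schwartz seminorms $|\cdot|_l$ independent of $\delta$.*

The left-hand sides are unchanged when $f$ is translated. Since $\mathcal D$ is invariant, spacelike separated fields and their exponentials commute on it. The convergence in (A2) is uniform on bounded sets of test functions, by equicontinuity.

A *limit* $\omega$ will mean a sequence $\delta_n\to0$ together with a free ultrafilter on $\mathbb N$. Bounded sequences in $\mathcal K$, modulo those whose norms tend to zero along the ultrafilter, form a Hilbert space $\mathcal K_\omega$. We write $\lim_\omega\Psi_n$ for the class of a sequence. Let $\mathcal D_\omega$ consist of the classes of sequences for which $\|(\delta_nH)^l\Psi_n\|$ is bounded for each $l$. By Lemma 2.2, $\delta_nH$ and $\phi_{\delta_n}(f)$ induce operators $H_\omega$ and $\phi_\omega(f)$ on $\mathcal D_\omega$.

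By (A2), the map $Q(\varphi)\Omega\mapsto\lim_\omega Q(\phi_\delta)\Omega$ identifies $\mathcal F$ with a translation invariant subspace of $\mathcal K_\omega$. On $\mathcal F\cap\mathcal D_\omega$ one has $\phi_\omega=\varphi$, because $\phi_\omega(f)$ is $H_\omega$-bounded and the polynomial vectors form a core for the free Hamiltonian. We shall use (A3) only through its consequence
$$\lim\nolimits_\omega\sigma(\delta)^{-1}j_\delta(g_0e_a)\Omega\in\mathcal F\qquad\text{for all }\omega\text{ and }a, \tag{2.2}$$
where the vector is read as zero if $\sigma(\delta)=0$.

Fix real functions $u\in C_c^\infty(\mathbb R)$ and $\theta\in C_c^\infty(\mathbb R^3)$ with $\int u=1$ and $\sum_{i\in\mathbb Z^3}\theta(\cdot-i)=1$, and put $k(x)=u(t)\theta(\mathbf x)$. In a nested commutator whose innermost entry is local, we allow the other test functions to depend on $t$ alone. They are understood to carry a spatial cutoff equal to one on a large ball, and by locality the result does not depend on it. For such test functions $\ddot\phi_\delta$ and $j_\delta$ agree. For $A\in\mathbb R^r$ define
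$$\Pi_\delta(A)=\dot\phi_\delta(Au),\qquad D_A=i[\Pi_\delta(A),\,\cdot\,].$$
For the free field, $D_A\varphi(x)=A$. Thus $D_A$ is an infinitesimal shift of the field, averaged over a time of order $\delta$.

It is convenient to adjust the normalization once and for all.

**Lemma 2.3.** *Without affecting (A1), (A2) or (2.2), one may take $Z$ to be smooth for small $\delta$, with $\Gamma=(\delta\partial_\delta Z)Z^{-1}$ symmetric and*
$$A\cdot\Gamma A=-i\langle[j_\delta(Atu),\phi_\delta(Ak)]\rangle . \tag{2.3}$$
*In particular, $\Gamma\to0$ as $\delta\to0$.*

*Proof.* Let $\rho$ be the Källén–Lehmann measure of $\phi$, which takes values in the real nonnegative matrices. Put $z(\delta)=\int|\hat u(\delta m)|^2d\rho(m)$, where $\hat u(m)=\int u(t)e^{imt}dt$. The spatial integral of $i\langle[\dot\phi(t,\mathbf x),\phi(0)]\rangle$ is $\int\cos(mt)\,d\rho(m)$. Hence
$$\langle D_A\phi_\delta(Ak)\rangle=A\cdot ZzZ^TA,\qquad i\langle[j_\delta(Atu),\phi_\delta(Ak)]\rangle=\tfrac12A\cdot Z(\delta\partial_\delta z)Z^TA .$$
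By (A2), $ZzZ^T\to1$, so $z$ is invertible for small $\delta$. Solve $\delta\partial_\delta\tilde Z=-\frac12\tilde Z(\delta\partial_\delta z)z^{-1}$ with $\tilde Zz\tilde Z^T=1$ at one small value of $\delta$. This identity then persists, so that $\tilde Z$ has the symmetric matrix $\Gamma=-\frac12\tilde Z(\delta\partial_\delta z)\tilde Z^T$, which gives (2.3). The matrix $O=\tilde ZZ^{-1}$ satisfies $O^TO\to1$. Replacing $Z$ by $\tilde Z$ therefore preserves (A1), (A2) and (2.2). Finally, (A2) and (2.3) give $\Gamma\to0$. ∎

From now on $\delta$ is so small that $\|\Gamma\|\le1$. For $0<\epsilon\le1$ put $f^\epsilon(x)=\epsilon^{-3}f(x/\epsilon)$ and $Y=Z(\delta)Z(\epsilon\delta)^{-1}$. Then
$$\phi_\delta(f^\epsilon)=\phi_{\epsilon\delta}(Y^Tf),\qquad j_\delta(f^\epsilon)=\epsilon^{-2}j_{\epsilon\delta}(Y^Tf). \tag{2.4}$$
Here $\|Y\|\le\epsilon^{-1}$, and $Y\to1$ as $\delta\to0$ for fixed $\epsilon$.

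## III. The Source at Short Distances

In Section 3.1 we show that a single number controls the source on all vectors of low degree at a given scale. In Section 3.2 we divide by this number and identify the limit.

### 3.1 The Size of the Source

For $0\le N\le4$ put
$$X_\delta(f_0,\dots,f_N)=j_\delta(f_0)\phi_\delta(f_1)\cdots\phi_\delta(f_N)\Omega .$$
This extends to a vector-valued tempered distribution $X_\delta(F)$ in $N+1$ points. The operator $\delta H$ acts on it by differentiating the test functions. Fix $\chi\in\mathcal S(\mathbb R^4)$ whose Fourier transform equals one on the unit ball. Suppressing a maximum over component indices, define
$$\eta(\delta)=\max_{N\le4}\ \sup_{x=(x_0,\dots,x_N)}(1+|x|)^{-41}\|X_\delta(\chi_{x_0},\dots,\chi_{x_N})\|,\qquad \bar\eta(\delta)=\sup_{0<\epsilon\le1}\epsilon^{1/2}\eta(\epsilon\delta).$$
By Lemma 2.2 the norms are bounded uniformly in $x$ and $\delta$, and by (A2) they tend to zero locally uniformly in $x$. Hence $\bar\eta(\delta)\to0$. By construction,
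$$\bar\eta(\epsilon\delta)\le\epsilon^{-1/2}\bar\eta(\delta). \tag{3.1.1}$$

**Lemma 3.1.1.** *There is a Schwartz seminorm such that $\|X_\delta(F)\|\le|F|\,\bar\eta(\delta)$.*

*Proof.* Take a Littlewood–Paley decomposition $F=\sum_{l\ge0}F_l$, with $\hat F_l$ supported in the ball of radius $2^l$. For every $\nu$ one has $\int(1+|x|)^{41}|F_l|\le2^{-\nu l}|F|_\nu$, with a Schwartz seminorm $|\cdot|_\nu$. The function $F_l$ is reproduced by convolution with $2^{4l}\chi(2^l\cdot)$ in each variable. Thus (2.4), with $\epsilon=2^{-l}$, gives
$$\|X_\delta(F_l)\|\le C\,2^{cl}\,\eta(2^{-l}\delta)\int(1+|x|)^{41}|F_l|$$
for an absolute constant $c$. Use $\eta(2^{-l}\delta)\le2^{l/2}\bar\eta(\delta)$ and sum over $l$, with $\nu>c+1$. ∎

If $\bar\eta$ vanishes at some scale, then $\Box\phi=0$ by this lemma. We assume in Chapters III and IV that $\bar\eta>0$.

The next lemma improves the exponent $41$. It ensures that the supremum defining $\eta$ is not lost at infinity in the limit.

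**Lemma 3.1.2.** *For $f_0,\dots,f_N$ in a bounded subset of $\mathcal S$,*
$$\|X_\delta((f_0)_{x_0},\dots,(f_N)_{x_N})\|\le C(1+|x|)^{40}\,\bar\eta(\delta).$$

*Proof.* We prove the bound with exponent $c_N=2N(N+1)$ by induction on $N$. By a partition of unity we may suppose that the $f_l$ are supported in a fixed ball, and by translation invariance that $x_0=0$. The case $N=0$ is then Lemma 3.1.1.

For $l\ge1$ apply (2.1) to $(f_l)_{x_l}$, with a step $\Theta$ varying only in $|t|\le1$. Both $h$ and $[\Box,\Theta]G(f_l)_{x_l}$ are supported in a ball of radius $C(1+|x|)$. Their derivatives are bounded independently of $x$, by Kirchhoff's formula. Each is therefore a sum of at most $C(1+|x|)^4$ translates, by vectors of length at most $C(1+|x|)$, of functions from a fixed bounded subset of $C_c^\infty$. Expanding produces at most $C(1+|x|)^{4N}$ terms, of three kinds.

Suppose first that a term contains a piece of $\Box h$ in position $l\ge1$. That factor is itself a source, with $N-l$ fields to its right. Lemma 2.2 removes the factors to its left, and the induction hypothesis bounds the term by $C(1+|x|)^{c_{N-1}}\bar\eta$.

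In all other terms the $N+1$ supports have bounded diameter and lie in a fixed time slab. If they all lie within a sufficiently large fixed distance of the origin, Lemma 3.1.1 applies. If not, they split into two nonempty, mutually spacelike groups. The fields of the group not containing $f_0$ can be commuted to the left of $j_\delta(f_0)$, and Lemma 2.2 and the induction hypothesis apply again.

Since $c_{N-1}+4N=c_N$ and $c_4=40$, the lemma follows. ∎

### 3.2 The Limit of the Source

Fix a limit $\omega$ and put $X(F)=\lim_\omega\bar\eta^{-1}X_\delta(F)$. By Lemma 3.1.1 this is a tempered distribution with values in $\mathcal D_\omega$. For a polynomial $Q$ of degree at most four, write
$$X(g;Q)=\lim\nolimits_\omega\bar\eta^{-1}j_\delta(g)Q(\phi_\delta)\Omega .$$

**Lemma 3.2.1.** *Let $g$ have compact support and let $Q$ be local, of degree at most four. Then $X(g;Q)\in\mathcal F$. If $Q(\varphi)=0$, then $X(g;Q)=0$.*

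*Proof.* Since $\sigma\le C\bar\eta$, condition (2.2) gives $X(g_0e_a)\in\mathcal F$. The same holds for all translates of $g_0$. These span a dense subspace of $\mathcal S$, so $X(g)\in\mathcal F$ for every $g$.

The function $y\mapsto X(g;Q_y)$ is continuous and polynomially bounded. By the spectrum condition at each scale, its Fourier transform is supported in the forward cone. On the open set where $Q_y$ is spacelike to $g$, it equals $Q_y(\varphi)X(g)\in\mathcal F$. Apply the Reeh–Schlieder argument to its component orthogonal to $\mathcal F$, and, when $Q(\varphi)=0$, to the function itself. ∎

For compactly supported test functions and $N\le4$, consider
$$K_N=\lim\nolimits_\omega\bar\eta^{-1}(-i)^N[\phi_\delta(f_1),[\dots,[\phi_\delta(f_N),j_\delta(g)]\dots]]\,\Omega . \tag{3.2.1}$$
This is a sum of vectors $Q(\varphi)X(g;Q')$. By Lemma 3.2.1, the relations of the free field may be used in both $Q$ and $Q'$. Hence $K_N$ is symmetric in $f_1,\dots,f_N$, and it vanishes if some $f_l$ is of the form $\Box h$ or is spacelike to $g$.

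Choose an open double cone containing the support of $g$, and use (2.1) with a step close to its base. One sees that $K_N$ depends on $f_l$ only through the restriction of $b_l=Gf_l$ to this double cone. Every smooth solution $b$ of the wave equation arises there as $Gf$, with $f$ a spatial cutoff of $[\Box,\Theta]b$. We thus obtain vectors $K_N(g;b_1,\dots,b_N)$ for arbitrary smooth solutions $b_l$.

**Lemma 3.2.2.** *One has $K_4=0$. For $1\le N\le3$ there are real symmetric $N$-linear maps $T_N:(\mathbb R^r)^N\to\mathbb R^r$ such that*
$$\langle\Omega,K_N(g;b_1,\dots,b_N)\rangle=\int g(x)\cdot T_N(b_1(x),\dots,b_N(x))\,dx . \tag{3.2.2}$$

*Proof.* Let $g$ be supported in a ball of radius $\epsilon\le1$, with $|\partial^\alpha g|\le C\epsilon^{-|\alpha|}$. Suppose that $|\partial^\alpha b_l|\le\mu_l\epsilon^{-|\alpha|}$ on the concentric ball of radius $C\epsilon$. Both bounds are required only up to a fixed finite order. We claim that
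$$\|K_N(g;b_1,\dots,b_N)\|\le C\,\epsilon^{N+1/2}\mu_1\cdots\mu_N . \tag{3.2.3}$$
Indeed, after a translation, $g=\epsilon^3\tilde g^{\,\epsilon}$ and $b_l$ is represented by $f_l=\epsilon\mu_l\tilde f_l^{\,\epsilon}$. Here $\tilde g$ and the $\tilde f_l$ have support in a fixed ball, and their derivatives up to the required order are bounded. By (2.4), the commutator in (3.2.1) is $\epsilon^{N+1}\mu_1\cdots\mu_N$ times the corresponding commutator at scale $\epsilon\delta$, up to matrices tending to one. Lemma 3.1.1 and (3.1.1) give (3.2.3).

An arbitrary $g\in C_c^\infty$ is a sum of $O(\epsilon^{-4})$ such pieces. For $N=4$ and fixed $b_l$, this gives $K_4=O(\epsilon^{1/2})$, so $K_4=0$.

Now let $1\le N\le3$, and first take the $b_l$ to be polynomials. The left side of (3.2.2) defines a distribution $c(x;b)$. Translation invariance gives
$$\partial_\mu c(x;b)=\sum_lc(x;b_1,\dots,\partial_\mu b_l,\dots,b_N).$$
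All sufficiently high derivatives vanish, so $c(x;b)$ is a polynomial in $x$. The form $c(0;b)$ is multilinear and Lorentz invariant.

Let the $b_l$ be homogeneous, of total degree $s$, and take $g=\tilde g(\cdot/\epsilon)$. Then (3.2.3) reads
$$\epsilon^4\Big(c(0;b)\cdot\textstyle\int\tilde g+O(\epsilon)\Big)=O(\epsilon^{N+s+1/2}).$$
Thus $c(0;b)=0$ if $N+s\ge4$. The remaining cases with $s>0$ are $(N,s)=(1,1),(2,1),(1,2)$. A nonzero value would give a Lorentz invariant linear functional on vectors or on traceless symmetric 2-tensors, and there is none. Hence $c(0;b)=T_N(b_1(0),\dots,b_N(0))$, and translation invariance proves (3.2.2) for polynomials. The map $T_N$ is real because $-i[\phi_\delta(f),\cdot\,]$ preserves hermiticity for real $f$.

For general $b_l$, partition $g$ as above. On each piece replace $b_l$ by its Taylor polynomial of degree three, which is again a solution. The remainder has $\mu_l=O(\epsilon^4)$. By (3.2.3), the total error on either side of (3.2.2) tends to zero. ∎

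We can now recover an interaction potential from the axioms.

**Theorem 3.2.3.** *For every limit $\omega$ there is a real polynomial $V$ on $\mathbb R^r$, of degree at most four and with $V(0)=0$, $\nabla V(0)=0$, such that for $N\le4$*
$$X(f_0,\dots,f_N)=J(f_0)\varphi(f_1)\cdots\varphi(f_N)\Omega,\qquad J=-:\!\nabla V(\varphi)\!:\;. \tag{3.2.4}$$

*Proof.* Put $T(A)=\sum_{N=1}^3T_N(A,\dots,A)/N!$ and $J=\,:\!T(\varphi)\!:$. By Wick's rule, the fourfold commutators of $J$ with $\varphi$ vanish, and its lower ones have the vacuum expectations (3.2.2). Also $\langle J\rangle=0=\langle j_\delta\rangle$. Fix $g\in C_c^\infty$. By continuity, the agreement of these commutators with $K_N$ extends to Schwartz functions $f_l$.

Choose the $f_l$ to carry only strictly negative energy transfer, so that $\phi_\delta(f_l)\Omega=0$ for every $\delta$. Then (3.2.1) reduces to $(-i)^N\varphi(f_1)\cdots\varphi(f_N)X(g)$, and the $\varphi(f_l)$ are annihilation operators for a dense set of one-particle vectors. The vector $X(g)-J(g)\Omega$ lies in $\mathcal F$. By the case $N=4$ it has no component with four or more particles, and by the cases $N\le3$ it has no other components. Thus $X(g)=J(g)\Omega$. It follows that $X(g;Q_y)=J(g)Q_y(\varphi)\Omega$ when $Q_y$ is spacelike to $g$, and then for all $y$ by the Reeh–Schlieder argument. Continuity gives the first identity in (3.2.4).

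It remains to show that $T$ is a gradient. For $1\le N\le3$, start from
$$\big\langle i\big[\delta H,\;D_A^{N-1}D_{B_1}\dot\phi_\delta(B_2k)\big]\big\rangle=0 .$$
The commutator with $\delta H$ replaces one factor $\Pi_\delta(\cdot)$ by $j_\delta(\cdot\,u)$, or replaces $\dot\phi_\delta(B_2k)$ by $j_\delta(B_2k)+\Delta\phi_\delta(B_2k)$. The Laplacian contributes nothing, by spatial translation invariance. Divide by $\bar\eta$ and pass to the limit.

The terms in which a factor $\Pi_\delta(A)$ was replaced vanish, since they contain $D_{B_1}\dot\varphi=0$. By translation invariance, the factor $\theta$ may be moved from one test function to another in the two remaining terms. This gives
$$\langle D_A^{N-1}D_{B_1}J(B_2k)\rangle=\langle D_A^{N-1}D_{B_2}J(B_1k)\rangle .$$
Hence $\partial_{B_1}(B_2\cdot T)=\partial_{B_2}(B_1\cdot T)$, and $T=-\nabla V$. ∎

## IV. Running Couplings and Positivity of the Energy

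For $N\ge1$ and $A,B\in\mathbb R^r$ define the running couplings
$$v_N(B;A)=-\langle D_A^N\,j_\delta(Bk)\rangle .$$
They are linear in $B$, homogeneous of degree $N$ in $A$, and smooth in $\delta$. By (A2), each $v_N$ tends to zero. Fix Euclidean norms on these finite-dimensional spaces of polynomials, and put $p=(|v_1|^2+|v_2|^2+|v_3|^2)^{1/2}$. By Theorem 3.2.3, in every limit
$$\lim\nolimits_\omega v_N(B;A)/\bar\eta=\partial_B\partial_A^NV(0),\qquad N=1,2,3. \tag{4.1}$$

We shall repeatedly use the following observation. An estimate $F_1\le CF_2+o(\bar\eta)$ holds as soon as $\lim_\omega F_1/\bar\eta\le C\lim_\omega F_2/\bar\eta$ for every $\omega$, these limits being finite and $C$ independent of $\omega$.

**Lemma 4.1.** *One has $p\le C\bar\eta$ and $\eta\le Cp+o(\bar\eta)$.*

*Proof.* The first bound follows from Lemmas 2.2 and 3.1.1. In the supremum defining $\eta$, the points with $|x|>R$ contribute at most $C\bar\eta/R$, by Lemma 3.1.2. On $|x|\le R$, the functions $\bar\eta^{-1}X_\delta(\chi_{x_0},\dots,\chi_{x_N})$ are equicontinuous, by Lemma 3.1.1. Therefore
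$$\lim\nolimits_\omega\eta/\bar\eta\le\max_N\sup_x\|J(\chi_{x_0})\varphi(\chi_{x_1})\cdots\varphi(\chi_{x_N})\Omega\| .$$
The right side is bounded by a fixed multiple of the coefficients of $V$. Now use (4.1). ∎

Put $\tau=\log(1/\delta)$. From now on we regard all quantities as functions of $\tau$ and denote $d/d\tau$ by a prime. Let $\lambda$ be the symmetric 4-linear form with $\lambda(A,A,A,A)=v_3(A;A)$. By (4.1), $|v_3|\le C|\lambda|+o(\bar\eta)$.

**Proposition 4.2.** *For $N=1,2,3$,*
$$v_N'=-(3-N)v_N+O(\bar\eta^2). \tag{4.2}$$
*Moreover, uniformly for $|A|=1$,*
$$v_3'(A;A)=\frac{3}{16\pi^2}\sum_{c,d}\lambda(A,A,e_c,e_d)^2+O\big((|v_1|+|v_2|)\bar\eta\big)+o(\bar\eta^2). \tag{4.3}$$

*Proof.* We have
$$\delta\partial_\delta\phi_\delta=(1+x\cdot\partial+\Gamma)\phi_\delta,\qquad \delta\partial_\delta j_\delta=(3+x\cdot\partial+\Gamma)j_\delta .$$
Integration by parts in the first identity gives
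$$\delta\partial_\delta\Pi_\delta(A)=-\Pi_\delta(A)+j_\delta(Atu)+\Pi_\delta(\Gamma A).$$
In the second identity, the spatial part of $x\cdot\partial$ does not contribute to $v_N$, by translation invariance. The temporal part contributes $\langle D_A^N(\partial_tj_\delta)(Btk)\rangle$. Invariance under time translations moves this derivative, with a minus sign, onto the $N$ factors $\Pi_\delta(A)$, each of which then becomes $j_\delta(Au)$. Altogether,
$$v_N'=-(3-N)v_N+R_N+O(\|\Gamma\|\bar\eta),$$
where
$$R_N=\sum_{l=0}^{N-1}\Big(\big\langle D_A^l\,i[j_\delta(Atu),D_A^{N-1-l}j_\delta(Bk)]\big\rangle-\big\langle D_A^l\,i[j_\delta(Au),D_A^{N-1-l}j_\delta(Btk)]\big\rangle\Big).$$

Every monomial in $R_N$ contains two sources and at most two further fields. It is thus a scalar product $\langle X_\delta(\cdots),Q(\phi_\delta)X_\delta(\cdots)\rangle$, which is $O(\bar\eta^2)$. By (2.3), $\Gamma=O(\bar\eta)$. This proves (4.2).

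By Theorem 3.2.3, $\lim_\omega R_N/\bar\eta^2$ is obtained by replacing $\phi_\delta,j_\delta$ with $\varphi,J$. It is a fixed quadratic form in $V$. Similarly, $\lim_\omega\Gamma/\bar\eta$ is a fixed linear function of the quadratic part of $V$. In view of (4.1), all terms involving the quadratic or cubic part of $V$ are covered by the errors in (4.3). It therefore suffices to compute $R_3(A;A)$ for the free field with $V(A)=\frac1{24}\lambda(A,A,A,A)$.

The two derivations must then act once on each factor $J$, since Wick monomials of different degrees have vanishing two-point function. This happens in no way for $l=0$, in one way for $l=1$ and in two ways for $l=2$. Furthermore,
$$D_A(A\cdot J)=-\tfrac12\sum_{c,d}\lambda(A,A,e_c,e_d):\!\varphi_c\varphi_d\!:\,.$$
Writing $W$ for the two-point function of one free massless field, we obtain
$$R_3(A;A)=\frac32\sum_{c,d}\lambda(A,A,e_c,e_d)^2\iint(t-s)\,u(t)u(s)\,w(t-s)\,dt\,ds,$$
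where
$$w(t)=\int i\big(W(t,\mathbf x)^2-\overline{W(t,\mathbf x)^2}\big)d\mathbf x=\int\frac{d\mathbf q}{(2\pi)^3}\,\frac{2\sin(2|\mathbf q|t)}{4|\mathbf q|^2}=\frac1{8\pi^2}\,\mathrm{PV}\frac1t .$$
The double integral equals $1/(8\pi^2)$, which proves (4.3). ∎

The flow shows that the three couplings control the entire source.

**Lemma 4.3.** *For large $\tau$ one has $\bar\eta\le Cp$. In particular, $p>0$.*

*Proof.* In the variable $\tau$, we have $\bar\eta(\tau)=\sup_{s\ge\tau}e^{-(s-\tau)/2}\eta(s)$, and $\bar\eta(s)\le e^{(s-\tau)/2}\bar\eta(\tau)$ for $s\ge\tau$. By (4.2), $p'\le C\bar\eta^2$. Since $\bar\eta\to0$, it follows that, uniformly for $s\ge\tau$,
$$p(s)\le p(\tau)+o(1)\,e^{(s-\tau)/2}\bar\eta(\tau)\qquad(\tau\to\infty).$$
Insert this in the bound $\eta(s)\le Cp(s)+o(\bar\eta(s))$, multiply by $e^{-(s-\tau)/2}$ and take the supremum over $s\ge\tau$. The result is $\bar\eta(\tau)\le Cp(\tau)+o(\bar\eta(\tau))$. ∎

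We now use positivity of the energy. Formally, $\sum_Ns^{N+1}v_N(A;A)/(N+1)!$ is the energy density produced by shifting the field by $sA$. The series need not converge, but locality controls the remainder of a truncation.

**Proposition 4.4.** *For $|A|=1$ and $|s|\le1$,*
$$\sum_{N=1}^6\frac{s^{N+1}}{(N+1)!}\,v_N(A;A)\ge-Cs^8 . \tag{4.4}$$

*Proof.* For $i\in\mathbb Z^3$, let $k_i$ be the spatial translate of $k$ by $i$, and put $\Pi_i=\dot\phi_\delta(Ak_i)$. Choose $q\in\mathbb N$ such that $k_i$ and $k_{i'}$ have spacelike separated supports whenever $i\ne i'$ and $i\equiv i'$ modulo $q$. We call the residue classes *colours*.

By Suzuki's product formulas [27], there are real numbers $\alpha_1,\dots,\alpha_n$ and colours $c_1,\dots,c_n$ such that, for noncommuting symbols $S_c$ indexed by the colours,
$$e^{s\alpha_1S_{c_1}}\cdots e^{s\alpha_nS_{c_n}}=e^{s\sum_cS_c}+O(s^8) \tag{4.5}$$
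as formal power series. Let $\Lambda\subset\mathbb Z^3$ be a cube. Let $\beta_m$ be conjugation by the product of the commuting unitaries $e^{is\alpha_m\Pi_i}$, over those $i\in\Lambda$ which have colour $c_m$. By Lemma 2.2,
$$E_\Lambda(s)=\langle\beta_1\cdots\beta_n(\delta H)\rangle$$
is smooth in $s$. It is nonnegative because $H\ge0$.

We first bound its eighth derivative. One has
$$\beta_1\cdots\beta_n(\delta H)-\delta H=\sum_m\beta_1\cdots\beta_{m-1}\big(\beta_m(\delta H)-\delta H\big),$$
$$\beta_m(\delta H)-\delta H=-s\alpha_m\sum_i\int_0^1e^{i\xi s\alpha_m\Pi_i}\,\dot\Pi_i\,e^{-i\xi s\alpha_m\Pi_i}\,d\xi ,$$
where $\dot\Pi_i=\ddot\phi_\delta(Ak_i)$ and the last sum runs over the $i\in\Lambda$ of colour $c_m$. When $\beta_1\cdots\beta_{m-1}$ is applied to one summand, all but a bounded number of unitaries cancel by locality. Thus $E_\Lambda$ is a sum of $O(|\Lambda|)$ terms, each involving a bounded number of fields and unitaries. Lemma 2.2 gives $|E_\Lambda^{(8)}(s)|\le C|\Lambda|$ for $|s|\le1$, uniformly in $\delta$, $A$ and $\Lambda$.

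Put $D^\Lambda=i[\sum_{i\in\Lambda}\Pi_i,\,\cdot\,]$. Then $E_\Lambda(0)=0$, and by (4.5), for $0\le N\le6$,
$$E_\Lambda^{(N+1)}(0)=\langle(D^\Lambda)^{N+1}(\delta H)\rangle=-\sum_{i\in\Lambda}\langle(D^\Lambda)^N\dot\Pi_i\rangle .$$
Unless $i$ lies within a fixed distance of the boundary, $D^\Lambda$ may be replaced by $D_A$. The summand then contributes $v_N(A;A)$, or zero if $N=0$. The boundary terms sum to $o(|\Lambda|)$. Apply Taylor's theorem, divide by $|\Lambda|$, and let $\Lambda$ increase to $\mathbb Z^3$. ∎

## V. Asymptotically Free Scalar Theories

We can now prove the main result. The separation into two cases is the familiar dichotomy between neutral and decaying modes; compare [20]. The last step is a variant of the Jost–Schroer–Pohlmeyer theorem [26][21].

**Theorem 5.1.** *Every asymptotically free scalar theory in four spacetime dimensions is free. That is, after a constant invertible linear change of the fields, $\phi_1,\dots,\phi_r$ are independent free fields with masses $m_1,\dots,m_r\ge0$.*

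*Proof.* If $\Box\phi=0$, then $Z$ is constant by (2.3). We absorb it into $\phi$, put $M=0$, and only Step 4 below is needed. Otherwise $\bar\eta>0$. By Lemmas 4.1 and 4.3, $\bar\eta$ and $p$ are comparable for large $\tau$, and both tend to zero. Put $p_-=(|v_1|^2+|v_2|^2)^{1/2}$ and $p_0=|v_3|$. By (4.2),
$$p_-'\le-p_-+Cp^2,\qquad|p_0'|\le Cp^2 . \tag{5.1}$$
For large $\tau$, the difference $p_--p_0$ is strictly decreasing wherever it vanishes. Hence either $p_-\le p_0$ for all large $\tau$, or $p_->p_0$ for all large $\tau$.

*Step 1: the first alternative is impossible.* Suppose that $p_-\le p_0$. Then (5.1) gives $(p_-/p_0)'\le-p_-/p_0+Cp_0$, so $p_-=o(p_0)$. Let $\ell$ be the average of $v_3(A;A)$ over the unit sphere. The average of $\sum_{c,d}\lambda(A,A,e_c,e_d)^2$ is a positive definite quadratic form in $\lambda$. Thus (4.3) gives $\ell'\ge cp_0^2$ for large $\tau$. Since $\ell\to0$, $p_0\to0$ and $|p_0'|\le Cp_0^2$, it follows that
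$$-\ell(\tau)\ge c\int_\tau^\infty p_0^2\ge c\,p_0(\tau).$$
For each large $\tau$ there is therefore a unit vector $A$ with $v_3(A;A)\le-cp_0$. Furthermore, (4.2) gives
$$(|v_1|/p_0^2)'\le-(2-Cp_0)\,|v_1|/p_0^2+C,$$
so $|v_1|\le Cp_0^2$.

Average (4.4) over $\pm s$ and take $s^2=Lp_0$, with $L$ fixed. Since $v_5\to0$, we obtain
$$p_0^3\big(CL-cL^2+o(1)L^3\big)\ge-CL^4p_0^4 .$$
For $L$ sufficiently large, this fails as $\tau\to\infty$.

*Step 2: there is no cubic coupling.* We now know that $p_->p_0$, so $p_-'\le-p_-(1-Cp_-)$. This shows first that $p_-$ decays exponentially, and then that $p=O(e^{-\tau})$. Integrating (4.2), and using $v_3\to0$, we find
$$v_1=O(\tau e^{-2\tau}),\qquad v_2=e^{-\tau}\bar v_2+O(e^{-2\tau}),\qquad v_3=O(e^{-2\tau}),$$
with $\bar v_2$ independent of $\tau$.

Suppose that $\bar v_2\ne0$. Then $\bar\eta$ is comparable to $e^{-\tau}$, and by (4.1), $\bar v_2(B;A)$ comes from a totally symmetric tensor. Hence $\bar v_2(A;A)<0$ for some unit vector $A$. With $s=e^{-3\tau/4}$, inequality (4.4) becomes
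$$O(\tau e^{-7\tau/2})-c\,e^{-13\tau/4}+O(e^{-15\tau/4})\ge0,$$
which is false for large $\tau$. Thus $\bar v_2=0$.

*Step 3: the field equation is linear.* We now have $p=O(\tau e^{-2\tau})$. Integrating (4.2) once more gives $v_2,v_3=O(\tau^2e^{-4\tau})$, and shows that $e^{2\tau}v_1(B;A)$ converges to $B\cdot MA$ for some real matrix $M$. In particular, $\bar\eta=O(\delta^2)$. Since $\Gamma=O(\bar\eta)$ is integrable in $\tau$, $Z(\delta)$ converges to an invertible matrix. Absorbing this matrix into $\phi$, we may assume that $Z(\delta)\to1$.

In any limit, put $\gamma=\lim_\omega\bar\eta/\delta^2<\infty$. By (4.1), $\gamma\nabla V(A)=MA$, so $M$ is symmetric. Theorem 3.2.3 yields
$$\lim\nolimits_\omega\delta^{-2}j_\delta(f)\Omega=-\varphi(Mf)\Omega=-\lim\nolimits_\omega\phi_\delta(Mf)\Omega .$$
Let $\psi=(\Box+M)\phi$ and $\psi_\delta(x)=\delta\psi(\delta x)$. We have shown that $\|\psi_\delta(f)\Omega\|\to0$.

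If $\rho_a$ is the Källén–Lehmann measure of $\psi_a$, then $\|\psi_\delta(g_0e_a)\Omega\|^2=\int n(\delta m)\,d\rho_a(m)$. Here $n(m)$ is the squared one-particle norm of $g_0$ for mass $m$, which is continuous and has $n(0)>0$. Fatou's lemma gives $\rho_a=0$. Hence $\psi\Omega=0$, and therefore $(\Box+M)\phi=0$.

*Step 4: the commutator is that of free fields.* Diagonalize $M$ orthogonally. A component with negative eigenvalue would annihilate $\Omega$ by the spectrum condition, contradicting (A2). So $M\ge0$. Because the field equation is linear, the sharp-time fields $\phi(\mathbf f,t)$ and $\dot\phi(\mathbf f,t)$, for $\mathbf f\in C_c^\infty(\mathbb R^3)$, are local polynomials depending smoothly on $t$.

In $[\dot\phi(\mathbf f,0),\phi(\mathbf g,0)]\Omega$, average both times with the weight $\delta^{-1}u(t/\delta)$, and split $\mathbf f$ into $O(\delta^{-3})$ pieces with supports of size $\delta$. By locality, each piece contributes $\delta^3$ times a commutator of two fields $\phi_\delta$. Up to a common translation, their test functions lie in a fixed bounded set. By (A2), each such commutator differs on $\Omega$ from its free value by $o(1)$, uniformly. Letting $\delta\to0$, we obtain
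$$[\dot\phi(\mathbf f,0),\phi(\mathbf g,0)]\Omega=-i\Big(\int\mathbf f\cdot\mathbf g\Big)\Omega .$$
The same argument, with $\delta^4$ in place of $\delta^3$, gives $[\phi(\mathbf f,0),\phi(\mathbf g,0)]\Omega=0$.

These are operator identities by the Reeh–Schlieder argument, and they hold at all times. Differentiating the first and using the field equation shows that the momenta commute. Hence $[\phi(x),\phi(y)]$ is the numerical commutator of independent free fields with mass matrix $M$. Together with the spectrum condition, this determines all Wightman functions by Wick's rule. ∎

## VI. Canonical Fields

We return to the CCR, and no longer assume (A1)–(A3). Boldface test functions are real and belong to $\mathcal S(\mathbb R^3;\mathbb R^r)$. We use the CCR in the Hamiltonian form of Araki [3] and Herbst [18], which does not require the momentum to be an operator.

**Definition 6.1.** *The Wightman fields $\phi$ are* canonical *if there are self-adjoint time-zero fields $\phi(\mathbf f)$ with the following properties.*

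*(i) The map $\mathbf f\mapsto\phi(\mathbf f)(1+H)^{-1/2}$ is linear and norm continuous with values in the bounded operators, and $\phi(f)=\int e^{itH}\phi(f(t,\cdot))e^{-itH}dt$.*

*(ii) One has $e^{i\phi(\mathbf f)}e^{i\phi(\mathbf g)}=e^{i\phi(\mathbf f+\mathbf g)}$, and spatial translations act covariantly on the $\phi(\mathbf f)$.*

*(iii) The operators $e^{i\phi(\mathbf f)}$ preserve $D(H^{1/2})$, and as forms on this domain*
$$e^{-i\phi(\mathbf f)}He^{i\phi(\mathbf f)}=H+\pi(\mathbf f)+\tfrac12\|\mathbf f\|_2^2, \tag{6.1}$$
*where $\pi(\mathbf f)$ is a form depending linearly on $\mathbf f$.*

Equation (6.1) is the integrated form of the relations $i[H,\phi(\mathbf f)]=\pi(\mathbf f)$ and $i[\pi(\mathbf f),\phi(\mathbf f)]=\|\mathbf f\|_2^2$. Throughout this chapter $Z=1$. Then $\phi_\delta$ is again canonical, with Hamiltonian $\delta H$. The derivation of the following energy bounds from the spectrum condition follows the idea of [18].

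**Lemma 6.2.** *For a canonical field, $\pi(\mathbf f)=i[H,\phi(\mathbf f)]$ on $\mathcal D$, and*
$$\pm\pi(\mathbf f)\le H+\tfrac12\|\mathbf f\|_2^2,\qquad\pm\phi(\mathbf f)\le C\|\mathbf f\|_{6/5}(1+H), \tag{6.2}$$
*with a universal constant $C$. Moreover, for $\Psi\in\mathcal D$,*
$$\|H^{1/2}\phi(\mathbf f)\Psi\|^2=\operatorname{Re}\langle\phi(\mathbf f)\Psi,\phi(\mathbf f)H\Psi\rangle+\tfrac12\|\mathbf f\|_2^2\|\Psi\|^2 . \tag{6.3}$$

*Proof.* The bound on $\pi$ follows from (6.1) and $H\ge0$. Let $P_l$ be a component of the spatial momentum. Differentiating the covariance relation in (ii) gives
$$e^{-i\phi(\mathbf f)}P_le^{i\phi(\mathbf f)}=P_l+\phi(\partial_l\mathbf f).$$
Conjugate $H+P_l\ge0$ by $e^{i\phi(\mathbf f)}$, conjugate $H-P_l\ge0$ by $e^{-i\phi(\mathbf f)}$, and add. The result is
$$H+\phi(\partial_l\mathbf f)+\tfrac12\|\mathbf f\|_2^2\ge0 .$$

Let $\Psi=Q(\phi)\Omega$ be a unit vector with $Q$ local, and put $F(\mathbf x)=\langle\Psi,\phi(\mathbf x)\Psi\rangle$. Optimizing the last inequality over $\mathbf f$ gives $\|\partial_lF\|_2^2\le2\langle\Psi,H\Psi\rangle$. By Sobolev's inequality, $F$ differs from a constant by a function of $L^6$-norm at most $C\langle\Psi,H\Psi\rangle^{1/2}$. The constant is zero, by locality, clustering and $\langle\phi\rangle=0$. Such vectors $\Psi$ form a core for $H$, so (6.2) follows.

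For $\Psi\in\mathcal D$, equation (6.1) and the spectral theorem give
$$\|H^{1/2}(e^{is\phi(\mathbf f)}-1)\Psi\|^2=s\langle\Psi,(\pi(\mathbf f)-i[H,\phi(\mathbf f)])\Psi\rangle+s^2I+o(s^2),$$
where $I$ is the right side of (6.3). The left side is nonnegative, so the linear term vanishes. The difference quotients are then bounded in $D(H^{1/2})$, whence $\phi(\mathbf f)\Psi\in D(H^{1/2})$. The group $e^{is\phi(\mathbf f)}$ is locally bounded and weakly continuous on this space, hence strongly continuous. The difference quotients therefore converge in $D(H^{1/2})$, which proves (6.3). ∎

**Proposition 6.3.** *A canonical field satisfies (A1) and (A2).*

*Proof.* Applying (6.2) to $\phi_\delta$ and integrating over time gives (A1). Thus Lemma 2.2 holds, and $\phi_\omega$ is defined in every limit. Let $\mathcal D_0$ be the space of vectors $Q(\phi_\omega)\Omega$.

For $\Psi=\Omega$, equation (6.3) says that the Källén–Lehmann measure has total mass equal to the unit matrix. By dominated convergence, $\phi_\omega$ has the two-point function of $\varphi$. Hence $\Box\phi_\omega\Omega=0$, and so $\Box\phi_\omega=0$ on $\mathcal D_0$. For compactly supported $\mathbf f$, the time-zero operators $\phi_\omega(\mathbf f)$ and $\pi_\omega(\mathbf f)=\dot\phi_\omega(\mathbf f)$ are therefore local polynomials in $\phi_\omega$.

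The two bounds (6.2) imply that $\phi_\delta(\mathbf f)(1+\delta H)^{-1}$ is uniformly bounded ([24], Section X.5). Let $\Psi=\lim_\omega\Psi_n$ with $\Psi_n=Q(\phi_{\delta_n})\Omega$. By (6.3), the vectors $\phi_{\delta_n}(\mathbf f)\Psi_n$ have uniformly bounded rescaled energy. Consequently $\phi_{\delta_n}(\mathbf f,t)\Psi_n$ is equicontinuous in $t$, and
$$\phi_\omega(\mathbf f)\Psi=\lim\nolimits_\omega\phi_{\delta_n}(\mathbf f)\Psi_n .$$
It follows that the operators $\phi_\omega(\mathbf f)$ commute. It also follows that the right side of (6.3) converges. The left side is lower semicontinuous, since
$$\|H^{1/2}\Xi\|^2\ge2\operatorname{Re}\langle H\Xi',\Xi\rangle-\langle\Xi',H\Xi'\rangle$$
and one may take for $\Xi'$ a polynomial representative of the limit vector. We conclude that
$$S=\|\mathbf f\|_2^2-i[\pi_\omega(\mathbf f),\phi_\omega(\mathbf f)]\ge0\quad\text{on }\mathcal D_0 .$$
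The two-point function gives $\langle S\rangle=0$. By the Cauchy–Schwarz inequality $S\Omega=0$, and by the Reeh–Schlieder argument $S=0$.

Differentiating $[\phi_\omega(\mathbf f,t),\phi_\omega(\mathbf g,t)]=0$ shows that $[\pi_\omega(\mathbf f),\phi_\omega(\mathbf g)]$ is symmetric in $\mathbf f$ and $\mathbf g$. By polarization it has the canonical value. A second differentiation shows that the momenta commute. Thus $\phi_\omega$ has the commutator and the two-point function of $\varphi$, and hence all its Wightman functions. Since $\omega$ was arbitrary, (A2) follows. ∎

Combining this with Theorem 5.1, we obtain our result on the dynamics which a representation of the CCR can carry.

**Theorem 6.4.** *Let $\phi_1,\dots,\phi_r$ be canonical scalar Wightman fields in four spacetime dimensions. Then either they are free, or there is a limit $\omega$ in which one of the normalized source vectors*
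$$\lim\nolimits_\omega\sigma(\delta)^{-1}\,\Box\phi_\delta(g_0e_a)\,\Omega$$
*has a nonzero component orthogonal to the Fock space of the limit fields. In particular, canonical fields satisfying (A3) are free.*

*Proof.* If no such limit exists, then (2.2) holds. Conditions (A1) and (A2) hold by Proposition 6.3, and the proof of Theorem 5.1 used nothing else. ∎

The theorem applies whether the time-zero representation is Fock, one of those constructed in [12], or any other. For an interacting canonical field, the Fock space is a proper invariant subspace of the space which the limit fields generate from the vacuum and the source. Since $r$ is arbitrary, adjoining finitely many further canonical scalars cannot absorb the missing states.

Finally, we comment on the scope of these results. Condition (A3) cannot be dropped from either theorem. A normalized sum of two independent free fields of different masses is canonical but is not a free field, and its source reveals the second field at short distances. One expects (A3) to fail in the same way when $\phi$ is coupled to fermions or gauge fields. The condition plays, for the single operator $\Box\phi$, the role which identification of the scaling limit with a free theory plays in the algebraic approach [8][6]. We have not proved that it follows from that identification, or from irreducibility of the time-zero fields at a fixed scale. Theories whose short-distance limit is not free lie outside the hypotheses of Theorem 5.1.
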